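# Essential spectrum, limits at infinity, and subgraphs of large girth

Claude

*Autonomous unpublished manuscript*

**Abstract.** On $\mathbb Z^d$, the essential spectrum of a Schrödinger operator is the union of the spectra of its limits at infinity. We determine all bounded-degree graphs on which this holds for every bounded potential. They are the graphs whose subgraphs of large girth have average degree at most $2+o(1)$. On every other graph, two potentials can have identical limits and different essential spectra. We also determine when the union is always closed, and when it can be replaced by the set of energies at which some limit has a bounded eigenfunction. The combinatorial step proves a conjecture of Benjamini, Fraczyk and Kun: every bounded-degree expander has a spanning expander subgraph of logarithmic girth.

## 1. Introduction

All graphs are simple and have degrees at most $D$, where $D\ge2$, except for two auxiliary graphs in Section 2. Let $G$ be infinite and connected. A *potential* is a bounded real function $V$ on its vertices. We study
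$$H=\Delta+V,\qquad \Delta f(x)=\sum_{y\sim x}\bigl(f(x)-f(y)\bigr).$$

Rooted graphs with potentials converge, $(G_n,V_n,x_n)\to(G',V',o')$, if for every $r$ the balls of radius $r$ about the roots can eventually be identified so that $V_n\to V'$. With a fixed bound on the potentials, this topology is compact and metrisable.

An *R-limit* of $H$, or *localisation at infinity*, is an operator $H'=\Delta+V'$ on a limit of $(G,V,x_n)$, where $x_n$ leaves every finite set. The set $\mathcal R(H)$ of R-limits is compact and invariant under change of root. Put
$$\Sigma_2(H)=\bigcup_{H'\in\mathcal R(H)}\sigma(H'),$$
$$\Sigma_\infty(H)=\{\lambda\in\mathbb R:\ H'f=\lambda f\text{ for some }H'\in\mathcal R(H)\text{ and some bounded }f\ne0\}.$$

### Previous results

On $\mathbb Z^d$ one has $\Sigma_2(H)=\sigma_{\rm ess}(H)=\Sigma_\infty(H)$; see [GI, RRS, LS, CL]. An early result of this type is Klaus's theorem on widely separated bumps [Kl]. The following is known on general graphs.

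- Breuer, Denisov and Eliaz [BDE] proved $\Sigma_2\subset\sigma_{\rm ess}$. They used regular graphs of growing girth to build an example where the inclusion is strict.
- Beckus and Eliaz [BE] proved $\sigma_{\rm ess}\subset\Sigma_\infty$ under subexponential growth. They proved that all three sets agree under *uniformly subexponential growth*: $\sup_x|B(x,r)|\le C_\gamma\gamma^r$ for every $\gamma>1$.
- Golénia and Truc [GT] computed the essential spectrum from localisations at infinity for Klaus-sparse graphs, without a growth assumption. The union over their chosen family of limits need not be closed.
- Špakula and Willett [SW] proved a theorem that gives $\Sigma_2=\sigma_{\rm ess}$ under Yu's property A; see also [Ge, LiS]. Without property A, their criterion fails for some band-dominated operator. That does not decide the question for the much smaller class of Schrödinger operators.

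Here *property A* means that for every $\varepsilon>0$ there are $R$ and probability measures $\mu_x$ on $B(x,R)$ with $\|\mu_x-\mu_y\|_1\le\varepsilon$ whenever $x\sim y$.

### New results

We first remove the growth hypothesis from the inclusion of [BE].

**Theorem A.** *For every $G$ and $V$,* $\ \Sigma_2(H)\subset\sigma_{\rm ess}(H)\subset\Sigma_\infty(H)$.

We then determine when each inclusion is an equality for all potentials. Write $|F|$ and $e(F)$ for the numbers of vertices and edges of $F$. For a class $\mathcal S$ of finite connected graphs, set
$$\mathfrak d(\mathcal S)=\lim_{g\to\infty}\ \sup\Bigl\{\frac{2e(F)}{|F|}:\ F\in\mathcal S,\ \operatorname{girth}F\ge g\Bigr\}.$$
Trees have infinite girth. Let $\mathfrak d(G)$ be this number for the class of all finite connected subgraphs of $G$, not necessarily induced. Let $\mathfrak d_{\rm rec}(G)$ be the number for those with infinitely many copies in $G$. Long paths show that $2\le\mathfrak d_{\rm rec}(G)\le\mathfrak d(G)$.

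A sequence of finite sets $F_n$ is *sparse* if the distance from $F_n$ to the union of the others is at least $2$ and tends to infinity. A *Klaus potential* is one that is constant outside the union of a sparse sequence.

**Theorem B.** *The following are equivalent.*

1. *$\sigma_{\rm ess}(H)=\Sigma_2(H)$ for every potential.*
2. *$\min\sigma_{\rm ess}(H)=\inf\Sigma_2(H)$ for every Klaus potential.*
3. *Any two Schrödinger operators on $G$ with the same R-limits have the same essential spectrum.*
4. *$\mathfrak d(G)=2$.*
5. *$G$ has property A.*

The implication (5)⇒(1) is due to [SW]. Condition (4) says that the large-girth mechanism of [BDE] is the only obstruction. Condition (3) says that when the usual formula fails, no other formula in terms of R-limits can replace it.

**Theorem C.** *$\Sigma_2(H)$ is closed for every potential if and only if $\mathfrak d_{\rm rec}(G)=2$.*

**Theorem D.** *$\sigma_{\rm ess}(H)=\Sigma_\infty(H)$ for every potential if and only if $G$ has uniformly subexponential growth.*

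The "if" part of Theorem D is [BE, Theorem 2.4].

The three geometric conditions are different. The $3$-regular tree has $\mathfrak d=2$ and exponential growth. Attach cubic graphs of growing girth, by one edge each, to successive vertices of a ray. The result has $\mathfrak d_{\rm rec}=2<\mathfrak d$. If each cubic graph is used infinitely often, then $\mathfrak d_{\rm rec}>2$.

The girth criteria rest on a theorem about finite graphs. Let $\partial S$ denote the edge boundary of a vertex set $S$. Call a nonempty finite graph an *$(\eta,N)$-expander* if $|\partial S|\ge\eta|S|$ whenever $|S|\le N$. The Cheeger constant $h(X)$ is the largest such $\eta$ for $N=|X|/2$.

**Theorem E.** *For every $D$ and $\eta>0$ there are $\kappa>0$ and $N_0$ with the following property. Every $(\eta,N)$-expander $X$ with $N\ge N_0$ has a spanning subgraph $Y$ with*
$$\operatorname{girth}Y\ge\kappa\log N,\qquad e(Y)\ge(1+\kappa)|Y|.$$
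*If $N=|X|/2$, one can also arrange $h(Y)\ge\kappa$.*

Benjamini, Fraczyk and Kun [BFK, Conjecture 1.1] conjectured that a graph with $h(X)>\eta$ has a spanning subgraph $Y$ with $h(Y)$ bounded below and $\operatorname{diam}Y/\operatorname{girth}Y$ bounded above, in terms of $D$ and $\eta$ only. They proved this when the expansion is sufficiently large relative to the degree. Theorem E proves the conjecture in full: $h(Y)\ge\kappa$ gives $\operatorname{diam}Y=O(\log|Y|)$, and for $|X|<2N_0$ one can take $Y=X$.

Large-girth subgraphs of a *power* of the graph were constructed by Kun [Ku], and recently, in spaces without property A, by Deng–Tian [DT] and Fu–Li–Zhang [FLZ]. Passing from a power to the graph itself is what [BFK] call the core of the problem.

For finitely generated groups, property A is equivalent to exactness [Oz]. Theorem B therefore shows that such a group is non-exact if and only if one, equivalently every, Cayley graph has $\mathfrak d>2$.

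All our results concern bounded degrees and bounded potentials. We do not treat the unbounded weighted Laplacians allowed in [GT].

### Standard tools

We use the Cheeger inequalities [Do]. On an $(\eta,N)$-expander,
$$\langle f,\Delta f\rangle\ge\frac{\eta^2}{2D}\|f\|^2 \tag{1.1}$$
whenever $|\operatorname{supp}f|\le N$. If $N=|X|/2$, this also holds for every $f$ of mean zero. We also use Chernoff's bound, the Lovász Local Lemma [AS], and McDiarmid's inequality [Mc]. Balls of radius $k$ have at most $D^{k+1}$ vertices.

## 2. Proof of Theorem E

We choose widely separated terminals and join them by random walks. The density of terminals is exponentially small in the length of the walks, so walks belonging to different terminals rarely meet. The Local Lemma then excludes these meetings together with short cycles and sparse cuts.

Assume $\eta\le1$. Put $n=|X|$, $P=1-\Delta/(2D)$ and $\rho=1-\eta^2/(4D^2)$. The matrix $P$ is symmetric, stochastic and positive semidefinite. Write $P^k(x,S)=\sum_{y\in S}P^k(x,y)$.

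Let $k_*$ be the largest integer with $D^{k_*+1}\le N$. For $k\le k_*$, (1.1) shows that the compression of $P$ to $B(x,k)$ has norm at most $\rho$. Hence
$$P^k(x,y)\le\rho^k\qquad(k\le k_*). \tag{2.1}$$

Fix an integer $a\ge1$ with $\rho^a\le D^{-10}$. For a large integer $r$ set
$$s=ar,\quad t=2s+1,\quad m=D^{2r+1},\quad \delta=\frac1{2m},\quad q=s^2,\quad \alpha=\frac q\delta,\quad N_0=D^{2t+1}.$$
Then $g:=\lfloor k_*/t\rfloor\ge2$. Below, $o(1)$ refers to $r\to\infty$ and is uniform in $X$ and $N\ge N_0$. In particular $\alpha\rho^t=o(1)$. The value of $r$ is eventually fixed in terms of $D$ and $\eta$.

### Step 1. Terminals

*There is a set $T$ of vertices, at mutual distances greater than $2r$, such that*
$$\delta/4\le P^k(v,T)\le2\delta\qquad\text{for all }v\text{ and all }k\ge s. \tag{2.2}$$

Mark the vertices independently with probability $\delta$. Let $T$ consist of the marked vertices that have no other marked vertex within distance $2r$. Each vertex lies in $T$ with probability between $\delta(1-m\delta)=\delta/2$ and $\delta$. Thus $\mathbb E\,P^s(v,T)\in[\delta/2,\delta]$.

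Changing the mark at $z$ changes $P^s(v,T)$ by at most $c_z=P^s(v,B(z,2r))$. We have $c_z\le m\rho^s$ and $\sum_zc_z\le m$. By McDiarmid's inequality, a deviation of at least $\delta/4$ from the mean has probability at most
$$2\exp\Bigl(-\frac{\delta^2}{8m^2\rho^s}\Bigr)\le2\exp\bigl(-D^{2r-4}/32\bigr).$$
This event depends only on the marks in $B(v,s+2r)$, so it shares variables with at most $D^{2s+4r+1}$ others. For large $r$, the symmetric Local Lemma gives (2.2) for $k=s$. It extends to $k\ge s$ because $P$ is stochastic.

Fix such a $T$. A ball of radius $r$ contains at most one terminal. So (2.1) gives $P^r(v,T)\le\rho^r$, and the same bound follows for every $k\ge r$. A walk of length at most $r$ cannot leave $B(v,r)$. Therefore
$$P^k\bigl(v,T\setminus B(v,r)\bigr)\le\rho^r\qquad\text{for all }v\text{ and all }k\ge0. \tag{2.3}$$

### Step 2. Routes

A *route* is a sequence $\omega=(\omega_0,\dots,\omega_t)$ with $\omega_0,\omega_t\in T$ and
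$$p(\omega):=\alpha\prod_{i=1}^tP(\omega_{i-1},\omega_i)>0.$$
Select each route independently with probability $p(\omega)\le\alpha\rho^t<1$. Let $Q$ be the multigraph on $T$ with one edge $\omega_0\omega_t$ for each selected route.

Position $i$ of a route is *owned* by $\omega_0$ if $i\le s$, and by $\omega_t$ otherwise. Reversing a route preserves its probability and respects ownership.

Let $\Gamma$ be the graph on $T$ joining terminals at distance at most $t$. Call all singletons of $T$ *admissible*. If $N=n/2$, also call admissible every $\Gamma$-connected set $S$ with $|S|\le|T|/2$.

We define three kinds of bad events, each with a *support* in $T$.

- **Collision.** Two given distinct routes, which share a vertex at positions with different owners, are both selected. The support is the set of their endpoints.
- **Short cycle.** A given set of $\ell\le g$ routes, forming a cycle on $\ell$ terminals, is selected. Loops and parallel pairs count as cycles. The support consists of these $\ell$ terminals.
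- **Sparse cut.** For a given admissible $S$, fewer than $2|S|$ selected routes start in $S$ and end outside $S$. The support is $S$.

Each event depends only on routes that start in its support. We claim that, for every $u\in T$,
$$\sum_{A:\ u\in\operatorname{supp}A}x_A=o(1),\qquad\text{where } x_A:=\mathbb P(A)\,e^{|\operatorname{supp}A|}. \tag{2.4}$$
Once these sums are at most $1/2$, the inequality $1-x\ge e^{-2x}$ on $[0,1/2]$ gives
$$x_A\prod_{B:\ \operatorname{supp}B\cap\operatorname{supp}A\ne\emptyset}(1-x_B)\ \ge\ x_Ae^{-|\operatorname{supp}A|}=\mathbb P(A).$$
The Local Lemma then provides a selection avoiding every bad event. We now prove (2.4).

*Collisions.* For $0\le i\le t$ and $0\le j\le s$, let $C_{ij}$ be the sum of $p(\omega)p(\omega')$ over all ordered pairs, possibly equal, such that $\omega_0=u$, $\omega_i=\omega'_j$, and $\omega'_0$ is not the owner of position $i$ of $\omega$. By reversing either route if necessary, the collision events whose support contains $u$ have total probability at most $4\sum_{i,j}C_{ij}$.

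For $j\le s$, the routes that start at $y$ and are at $v$ at time $j$ have total probability
$$\alpha P^j(y,v)P^{t-j}(v,T)\le2qP^j(y,v).$$
If $i\le s$, this and (2.3) give
$$C_{ij}\le4q^2P^{i+j}(u,T\setminus\{u\})\le4q^2\rho^r.$$
If $i>s$, put $k=t-i$. Then
$$C_{ij}\le2q\alpha\sum_vP^i(u,v)\sum_{\substack{y,z\in T\\y\ne z}}P^j(v,y)P^k(v,z).$$
At least one of $y,z$ lies outside $B(v,r)$. By (2.3), the inner sum is at most $\rho^r\bigl(P^j(v,T)+P^k(v,T)\bigr)$. Since $i>s$, (2.2) now gives
$$C_{ij}\le2q\alpha\rho^r\cdot4\delta=8q^2\rho^r.$$
Collisions thus contribute at most $32e^4(t+1)^2q^2\rho^r$ to (2.4). This is $o(1)$, because $t$ and $q$ are polynomial in $r$.

*Short cycles.* Traverse the cycle starting from $u$ and concatenate its routes, each of which has two possible directions. By (2.1), the cycles of length $\ell\le g$ through $u$ have total probability at most
$$(2\alpha)^\ell P^{t\ell}(u,u)\le(2\alpha\rho^t)^\ell.$$
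They contribute at most $\sum_{\ell\ge1}(2e\alpha\rho^t)^\ell=o(1)$.

*Sparse cuts.* Put $I(S,S')=\sum_{x\in S}P^t(x,S')$. We first show that every admissible $S$ satisfies
$$I(S,T\setminus S)\ge(\delta/8-4\rho^t)|S|. \tag{2.5}$$
For singletons this follows from (2.1) and (2.2). Suppose $N=n/2$. Then (1.1) gives
$$\Bigl|I(S,S')-\frac{|S||S'|}n\Bigr|\le\rho^t\sqrt{|S||S'|}.$$
Averaging (2.2) over $v$ gives $\delta n/4\le|T|\le2\delta n$. If $|S|\le\delta n/8$, then
$$I(S,T\setminus S)=I(S,T)-I(S,S)\ge(\delta/4-\delta/8-\rho^t)|S|.$$
If $\delta n/8<|S|\le|T|/2$, then $\delta n/8\le|T\setminus S|\le16|S|$, and the estimate with $S'=T\setminus S$ gives (2.5).

For large $r$, the expected number $\alpha I(S,T\setminus S)$ of selected routes leaving $S$ is therefore at least $q|S|/16\ge4|S|$. By Chernoff's bound, the bad event has probability at most $e^{-q|S|/128}$.

The degrees of $\Gamma$ are at most $D^{t+1}$. Traversing a spanning tree shows that at most $D^{2(t+1)k}$ connected sets of size $k$ contain $u$. Sparse cuts therefore contribute at most
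$$\sum_{k\ge1}\bigl(e^{1-q/128}D^{2(t+1)}\bigr)^k=o(1),$$
since $q=s^2$ and $t=2s+1$. This proves (2.4).

Fix $r$ large and a selection avoiding all bad events. Then $Q$ is simple and has girth greater than $g$. At least two selected routes start at each terminal, so $e(Q)\ge2|T|$. If $N=n/2$, splitting a set into its $\Gamma$-components gives
$$|\partial_QS|\ge2|S|\qquad\text{whenever }|S|\le|T|/2. \tag{2.6}$$

### Step 3. The spanning subgraph

For a selected route $\omega$, let $i\le s+1$ be the least index with $\omega_i\in\{\omega_{s+1},\dots,\omega_t\}$. We have $i\ge1$. Otherwise, since $\omega_0\neq\omega_t$, the route would collide with another selected route starting at $\omega_0$.

Assign $\omega_0,\dots,\omega_{i-1}$ to the terminal $\omega_0$, and $\omega_{s+1},\dots,\omega_t$ to the terminal $\omega_t$. Let $e_\omega$ be the edge $\omega_{i-1}\omega_i$ of $X$.

The set $B_u$ of vertices assigned to $u$ is connected, contains $u$, and lies in $B(u,s)$. These sets are pairwise disjoint. Within one route this follows from the choice of $i$, and between routes it follows from the absence of collisions. The edge $e_\omega$ joins $B_{\omega_0}$ to $B_{\omega_t}$.

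By (2.2), every vertex is within distance $s$ of $T$. Using a breadth-first forest grown from $\bigcup_uB_u$, enlarge the sets $B_u$ to a partition of the vertices into connected *cells* $C_u\subset B(u,2s)$. Each cell has at most $K=D^{2s+1}$ vertices.

Let $Y$ consist of a spanning tree of each cell together with all the edges $e_\omega$. Contracting the cells turns $Y$ into $Q$. A cycle of $Y$ projects to a nonempty closed trail of $Q$ that is no longer than the cycle. Hence
$$\operatorname{girth}Y\ge g+1>\frac{k_*}t\ge\frac{\log_DN}{2t},\qquad e(Y)-n=e(Q)-|T|\ge|T|\ge\frac nK.$$

Finally, suppose $N=n/2$. Let $U$ be a vertex set and put $b=|\partial_YU|$. At most $b$ cells are split by $U$. One of $U$ and $U^c$, say $U'$, contains at most $|T|/2$ whole cells. Let $S$ be the set of their terminals. Each edge of $\partial_QS$ corresponds to an edge that lies in $\partial_YU$ or meets a split cell. So (2.6) gives $|S|\le(1+DK)b$, and
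$$\min(|U|,|U^c|)\le|U'|\le K(|S|+b)\le K(2+DK)\,b.$$
Since $t$ and $K$ depend only on $D$ and $\eta$, Theorem E follows. ∎

### A reformulation of $\mathfrak d\le 2$

**Lemma 2.1.** *A finite graph $F$ of girth greater than $N$ with $e(F)>(1+\eta)|F|$ contains a connected $(\eta,N)$-expander.*

*Proof.* Among subgraphs with $e(X)>(1+\eta)|X|$, take one with the fewest vertices. It is connected. By minimality, more than $(1+\eta)|S|$ of its edges meet any nonempty vertex set $S$. If $|S|\le N$, then $S$ spans a forest, so fewer than $|S|$ of these edges lie inside $S$. ∎

Let $\mathcal S$ be a class of finite connected graphs that is closed under taking connected subgraphs. It is *uniformly locally amenable* (ULA) if for every $\varepsilon>0$ there is $K$ such that every $F\in\mathcal S$ has a nonempty vertex set $S$ with $|S|\le K$ and $|\partial_FS|\le\varepsilon|S|$. By passing to a component, we may take $S$ connected.

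**Corollary 2.2.** *$\mathcal S$ is ULA if and only if $\mathfrak d(\mathcal S)\le2$.*

*Proof.* Failure of ULA means that, for some $\eta>0$, the class contains $(\eta,N)$-expanders for every $N$. In that case Theorem E, followed by passage to a densest component of $Y$, gives $\mathfrak d(\mathcal S)\ge2+2\kappa$. The converse follows from Lemma 2.1. ∎

A bounded-degree graph has property A if and only if its finite connected subgraphs form a ULA class. One direction is due to [BNSWW] and the other to Elek [El]. This proves (4)⇔(5) in Theorem B. Property A is not used again.

## 3. Localisation of approximate eigenfunctions

For an operator $L$ and $f\ne0$, write $\nu(f)=\|Lf\|/\|f\|$. The next proof slices a weight logarithmically; compare [RWZ].

**Lemma 3.1.** *Let $\mathcal S$ be ULA and $\varepsilon>0$. There is $K(\varepsilon)$ with the following property. Let $G'$ be a connected graph whose finite connected subgraphs lie in $\mathcal S$. Let $L=\Delta+W$ on $G'$, and let $f\ne0$ be finitely supported. Then there is a connected set $S$ with*
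$$|S|\le K(\varepsilon),\qquad \mathbf 1_Sf\ne0,\qquad \nu(\mathbf 1_Sf)\le\nu(f)+\varepsilon.$$

*Proof.* Normalise $\|f\|=1$. Let $F$ be the graph induced by $\operatorname{supp}f$ and its neighbours. Put
$$w(x)=\sum_y(2D)^{-d(x,y)}|f(y)|^2.$$
Then $w\ge|f|^2$ and $\sum_xw(x)\le2$. The function $\log_{2D}w$ changes by at most $1$ along an edge. Give the edge $xy$ weight $w(x)+w(y)$, so that the total edge weight is at most $2D$.

Fix an integer $J$. For $j\in\{0,\dots,J-1\}$, divide the vertices of $F$ into layers according to the value of $\lfloor(\log_{2D}w-j)/J\rfloor$. An edge joins different layers for at most one $j$. Choose $j$ so that these edges have total weight at most $2D/J$.

On a layer $Z$, the weight $w$ varies by a factor of at most $(2D)^J$. Apply ULA with parameter $\varepsilon'=J^{-1}(2D)^{-J}$, repeatedly removing a connected set from a component of what remains. This partitions $Z$ into connected sets of size at most some $K=K(\mathcal S,J)$. It cuts at most $\varepsilon'|Z|$ edges, and their total weight is at most $(2/J)\sum_Zw$.

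Altogether we obtain a partition $(S_i)$ of the vertices of $F$ whose cut edges weigh at most $(2D+4)/J$. Now
$$L(\mathbf 1_{S_i}f)=\mathbf 1_{S_i}Lf+\xi_i,\qquad \xi_i(x)=\sum_{y\sim x}\bigl(\mathbf 1_{S_i}(x)-\mathbf 1_{S_i}(y)\bigr)f(y).$$
By Cauchy–Schwarz, $\sum_i\|\xi_i\|^2\le2D(2D+4)/J$, which is at most $\varepsilon^2$ for large $J$. Hence
$$\Bigl(\sum_i\|L(\mathbf 1_{S_i}f)\|^2\Bigr)^{1/2}\le\nu(f)+\varepsilon,\qquad\sum_i\|\mathbf 1_{S_i}f\|^2=1.$$
One of the sets $S_i$ therefore has the required properties. ∎

**Proof of (4)⇒(1) in Theorem B, and of "if" in Theorem C.** The inclusion $\Sigma_2\subset\sigma_{\rm ess}$ of [BDE] follows by transplanting finitely supported approximate eigenfunctions of an R-limit to distant parts of $G$. For the rest we use the nesting argument of Lindner and Seidel [LiS].

For Theorem B, let $\lambda\in\sigma_{\rm ess}(H)$ and put $H_n=H$. Choose finitely supported unit vectors $f_n$, whose supports leave every finite set, with $\|(H_n-\lambda)f_n\|\le2^{-n}$.

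For Theorem C, let $\lambda\in\overline{\Sigma_2(H)}$. Choose $H_n\in\mathcal R(H)$ and finitely supported unit vectors $f_n$ satisfying the same inequality. Every finite connected subgraph of a limit graph has infinitely many copies in $G$.

In both cases Corollary 2.2 allows us to apply Lemma 3.1 to $H_n-\lambda$, with constants independent of $n$. Apply it successively with $\varepsilon=2^{-n},2^{-n+1},\dots,2^{-1}$. After normalisation, we get unit vectors $f_{n,n},\dots,f_{n,1}$ with nested supports inside $\operatorname{supp}f_n$, and
$$\operatorname{diam}\operatorname{supp}f_{n,k}\le K(2^{-k}),\qquad\|(H_n-\lambda)f_{n,k}\|\le2^{1-k}.$$

Root $H_n$ at a point of $\operatorname{supp}f_{n,1}$. Along a subsequence, the rooted operators converge to some $H'\in\mathcal R(H)$. For fixed $k$, the vectors $f_{n,k}$ are supported within a fixed distance of the root. Along a further subsequence, they converge for every $k$ to unit vectors $f^{(k)}$ with $\|(H'-\lambda)f^{(k)}\|\le2^{1-k}$. Thus $\lambda\in\sigma(H')$. ∎

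## 4. Essential spectrum that the limits miss

A large constant potential almost decouples a set from its surroundings.

**Lemma 4.1.** *Let $0<c\le1$ and $M=4D^2/c$. Suppose $V=M$ outside a set $Z$. If $f\in\ell^2(G)$ and $f_Z=\mathbf 1_Zf$ satisfies $\langle f_Z,Hf_Z\rangle\ge c\|f_Z\|^2$, then $\langle f,Hf\rangle\ge\frac c2\|f\|^2$.*

*Proof.* Put $f'=f-f_Z$. Then $\langle f',Hf'\rangle\ge M\|f'\|^2$. The cross terms are bounded in absolute value by
$$2D\|f_Z\|\|f'\|\le\tfrac c2\|f_Z\|^2+\tfrac M2\|f'\|^2.$$
Since $M\ge c$, the claim follows. ∎

For a finite set $F$ and $x\in F$, let $V_F(x)$ be minus the number of neighbours of $x$ outside $F$. If $V=V_F$ on $F$, the compression of $H$ to $F$ is the Laplacian $\Delta_F$ of the induced graph. Laplacians of small-set expanders were used to construct ghost operators in [RW]. Lemma 4.1 lets us implement them with a potential.

**End of the proof of Theorem B.** Clearly (1) implies (2) and (3). Suppose that $\mathfrak d(G)>2+4\eta$ for some $\eta\in(0,1]$. We show that (2) and (3) both fail.

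There are subgraphs $F$ of arbitrarily large girth with $e(F)\ge(1+2\eta)|F|$. They contain cycles, so their sizes tend to infinity with the girth. After deleting any prescribed finite set of vertices, the sufficiently large ones still satisfy $e(F)>(1+\eta)|F|$. By Lemma 2.1, we can choose inductively a sparse sequence $(F_n)$ such that $F_n$ induces an $(\eta,n)$-expander. Here we use that adding edges preserves expansion.

Put $c=\eta^2/(2D)$ and $M=4D^2/c$. Let $V=V_{F_n}$ on $F_n$ and $V=M$ elsewhere. This is a Klaus potential.

*Failure of (2).* The normalised indicators of the $F_n$ are orthonormal and have energy zero. Hence $\min\sigma_{\rm ess}(H)\le0$.

Now let $f$ be finitely supported on an R-limit $H'$. Its transplants to $G$ eventually meet only sets $F_n$ with $n\ge|\operatorname{supp}f|$. By (1.1) and Lemma 4.1, $\langle f,H'f\rangle\ge\frac c2\|f\|^2$. Thus $\inf\Sigma_2(H)\ge c/2$.

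*Failure of (3).* Let $\mathcal L=\mathcal R(\Delta+V)\cup\mathcal R(\Delta+M)$. Choose a sequence $\Lambda_k\in\mathcal L$ that has every element of $\mathcal L$ as a limit point. Choose $U_k\in\{V,M\}$ with $\Lambda_k\in\mathcal R(\Delta+U_k)$.

There are arbitrarily distant vertices $x_k$ for which $(G,U_k,x_k)$ is within $1/k$ of $\Lambda_k$. We can therefore choose such vertices, and indices $n_k$, so that the balls $B_k=B(x_k,k)$ satisfy:

- the sequence $B_1,F_{n_1},B_2,F_{n_2},\dots$ is sparse;
- $B_k$ meets only sets $F_n$ with $n\ge D^{k+1}$.

Let $W=U_k$ on $B_k$ and $W=M$ elsewhere. Let $W'=V$ on $\bigcup_kF_{n_k}$ and $W'=W$ elsewhere.

The operators $\Delta+W$ and $\Delta+W'$ have the same R-limits. Indeed, the balls $B_k$ show that both have every element of $\mathcal L$ as an R-limit. Along a sequence whose distance from $\bigcup_kF_{n_k}$ tends to infinity, their limits coincide. Along a sequence escaping to infinity at bounded distance from this union, both have their limits in $\mathcal L$.

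The indicators of the $F_{n_k}$ give $\min\sigma_{\rm ess}(\Delta+W')\le0$. On the other hand, $W=M$ outside the pairwise non-adjacent sets $B_k\cap F_n$ with $U_k=V$. Each of these has at most $n$ vertices, so the compression of $\Delta+W$ to it is at least $c$ by (1.1). Lemma 4.1 gives $\Delta+W\ge c/2$. The two essential spectra differ. ∎

**Proof of "only if" in Theorem C.** Suppose $\mathfrak d_{\rm rec}(G)>2$. By Lemma 2.1, there is $\eta\in(0,1]$ such that for every $k\geq 1$ some connected $(\eta,k)$-expander has infinitely many copies in $G$. Define $c$ and $M$ as above.

By compactness and a diagonal choice, we can find vertex sets $F_{k,j}$ of such copies with two properties. First, the whole double family is sparse. Second, for fixed $k$, the graph $G$ with the set $F_{k,j}$ marked, rooted in that set, converges as $j\to\infty$ to a graph $G_k$ with a marked finite set $F_k$.

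Let $H_k(b)$ be the operator on $G_k$ with potential $V_{F_k}+b$ on $F_k$ and $M$ elsewhere. The bottom of its spectrum is continuous in $b$. It is at most $0$ for $b=0$, and at least $c/2$ for $b=c$ by Lemma 4.1. Choose $b_k\in[0,c]$ with
$$\min\sigma(H_k(b_k))=\frac c{2k}.$$

On $G$, put $V=V_{F_{k,j}}+b_k$ on $F_{k,j}$ and $V=M$ elsewhere. Every $H_k(b_k)$ is an R-limit of $H$. Up to change of root, any other R-limit arises along a sequence whose distance from $\bigcup_jF_{k,j}$ tends to infinity for each $k$. Such a limit is at least $c/2$, by (1.1) and Lemma 4.1 as before.

Thus $\Sigma_2(H)\subset(0,\infty)$ contains every $c/(2k)$. It is not closed. ∎

## 5. Bounded eigenfunctions

### Proof of Theorem A

Only the second inclusion remains. Let $\lambda\in\mathbb R\setminus\Sigma_\infty(H)$. Write $L=H-\lambda$, and $L'=H'-\lambda$ for $H'\in\mathcal R(H)$. The absolute row and column sums of all these matrices are at most $b=2D+\|V-\lambda\|_\infty$.

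*Step 1. The limits are invertible on $\ell^1$.* We start with the classical Favard argument; see [CL]. There is $C$ such that
$$\|f\|_\infty\le C\|L'f\|_\infty$$
for every $L'$ and every bounded $f$. Otherwise take $\|f_n\|_\infty=1$ with $\|L_n'f_n\|_\infty\to0$, root at a point where $|f_n|\ge1/2$, and pass to a limit. This would give $\lambda\in\Sigma_\infty(H)$.

The adjoint of $L':\ell^1\to\ell^1$ is thus bounded below, so $L'$ is onto. It is injective because $\ell^1\subset\ell^\infty$. Its inverse has norm at most $C$. Write $\mathcal G'(\cdot,x)=(L')^{-1}\mathbf 1_x$. This kernel is symmetric, as one sees by pairing $\mathcal G'(\cdot,x)$ with $L'\mathcal G'(\cdot,y)$.

*Step 2. The kernels have uniformly small tails.* Fix $\varepsilon>0$. There is $R$ such that, for all but finitely many $x\in G$, some $\varphi$ supported in $B(x,R)$ satisfies
$$\|\varphi\|_1\le C,\qquad\|L\varphi-\mathbf 1_x\|_1\le\varepsilon. \tag{5.1}$$
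If not, take distinct vertices $x_n$ at which this fails for $R=n$, and pass to an R-limit with root $o'$. Transplanting a sufficiently large truncation of $\mathcal G'(\cdot,o')$ gives a contradiction.

By taking limits, (5.1) can also be satisfied at every vertex $x$ of every R-limit, with the same $R$. There it implies $\|\varphi-\mathcal G'(\cdot,x)\|_1\le C\varepsilon$. Hence the kernel
$$\Theta'(y,x)=\mathcal G'(y,x)\,\mathbf 1_{\{d(x,y)>R\}}$$
has absolute column sums at most $C\varepsilon$. By symmetry, its absolute row sums satisfy the same bound.

*Step 3. A parametrix on $\ell^2$.* Using (5.1) for a sequence of tolerances tending to zero, choose functions $\varphi_x$, $x\in G$, with $\|\varphi_x\|_1\le C$ and $\|L\varphi_x-\mathbf 1_x\|_1\to0$ as $x\to\infty$. Along any sequence defining an R-limit, these functions converge pointwise to the corresponding columns of $\mathcal G'$. Indeed, every pointwise limit point is an $\ell^1$ solution of $L'\varphi=\mathbf 1_x$, and that solution is unique.

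Take $R$ from Step 2 with $\varepsilon=1/(4bC)$. Define
$$A(y,x)=\varphi_x(y)\,\mathbf 1_{\{d(x,y)\le R\}},\qquad E=LA-1.$$
Both matrices have bounded entries and finite range, so they are bounded on $\ell^2$.

Along a sequence defining an R-limit, $E$ converges entrywise to $-L'\Theta'$, whose absolute row and column sums are at most $1/4$. By compactness, all but finitely many rows and columns of $E$ have absolute sum at most $1/2$. By the Schur test, $E$ is a finite-rank operator plus an operator of norm at most $1/2$.

So $L$ is right invertible modulo compact operators. Since $L$ is self-adjoint, it is Fredholm, and $\lambda\notin\sigma_{\rm ess}(H)$. ∎

### Proof of Theorem D

The "if" part is [BE, Theorem 2.4]. Suppose that $G$ does not have uniformly subexponential growth. We construct a Klaus potential with $0\in\Sigma_\infty(H)\setminus\sigma(H)$. Write $S_r(x)$ for the sphere of radius $r$ about $x$.

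*Step 1. There is $\gamma>1$ such that, for every $r\ge1$, infinitely many vertices $o$ satisfy $|S_r(o)|\ge\gamma^r$.*

Otherwise, for each $\gamma>1$ there are $r$ and a finite set $Z$ with $|S_r(x)|\le\gamma^r$ for $x\notin Z$. Start at $x$ and repeatedly jump to a uniformly chosen vertex at distance $r$. A geodesic visits each point of $Z$ at most once. So every vertex of $S_{kr}(x)$ is reached after $k$ jumps with probability at least $D^{-r|Z|}\gamma^{-kr}$.

It follows that $|S_j(x)|\le D^{r|Z|+r}\gamma^j$ for all $x$ and $j$. This is uniformly subexponential growth, a contradiction.

*Step 2. The potential.* Choose a sparse sequence of balls $F_r=B(o_r,r)$ with $|S_r(o_r)|\ge\gamma^r$. Put
$$c=\min\{1,(\log\gamma)^2/64\},\qquad M=4D^2/c.$$

Fix $r$ and a breadth-first spanning tree of $F_r$ rooted at $o_r$. Let $X_0=o_r,X_1,\dots,X_r$ be the tree path to a uniformly random point of $S_r(o_r)$. Let $\theta(x)$ be the probability that this path visits $x$. Define $\psi>0$ on $F_r$ by
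$$\psi(x)^2=\sum_y(2D)^{-d(x,y)}\theta(y).$$
Then $\psi^2\ge\theta$ and $\sum\psi^2\le2(r+1)$. Also $\psi(y)/\psi(x)\le\sqrt{2D}$ for neighbours $x,y$.

Define $V$ on $F_r$ by
$$\deg x+V(x)=c+\sum_{y\in F_r,\ y\sim x}\frac{\psi(y)}{\psi(x)}. \tag{5.2}$$
The right side is at most $C_0=1+D\sqrt{2D}$. Put $V=M$ outside the balls. For $f$ supported in $F_r$,
$$\langle f,Hf\rangle=c\|f\|^2+\sum_{xy}\psi(x)\psi(y)\Bigl|\frac{f(x)}{\psi(x)}-\frac{f(y)}{\psi(y)}\Bigr|^2.$$
Here and below, $\sum_{xy}$ runs over the edges inside $F_r$. Lemma 4.1 gives $H\ge c/2$.

*Step 3. A large positive solution.* Let $H_r$ have potential $V$ on $F_r$ and $M$ elsewhere. Again $H_r\ge c/2$. Put $u=H_r^{-1}\mathbf 1_{F_r}\in\ell^2$. The off-diagonal entries of $H_r$ are nonpositive, so $H_r^{-1}=\int_0^\infty e^{-\tau H_r}d\tau$ preserves positivity, and $u\ge0$.

On $F_r$, the equation $H_ru=1$ and (5.2) give $u\ge1/C_0$ and
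$$\sum_{y\in F_r,\ y\sim x}\frac{u(y)}{u(x)}\le c+\sum_{y\in F_r,\ y\sim x}\frac{\psi(y)}{\psi(x)}.$$
Multiply by $\psi(x)^2$ and sum over $x\in F_r$. With $\phi=\log(u/\psi)$ and the inequality $2\cosh z-2\ge z^2$, this yields
$$\sum_{xy}\psi(x)\psi(y)\bigl(\phi(x)-\phi(y)\bigr)^2\le2c(r+1).$$

The random path uses the tree edge from a parent $x$ to a child $y$ with probability
$$\theta(y)\le\sqrt{\theta(x)\theta(y)}\le\psi(x)\psi(y).$$
By Cauchy–Schwarz,
$$\mathbb E\,\phi(X_r)-\phi(o_r)\le\sqrt{2cr(r+1)}\le\tfrac r4\log\gamma.$$
Since $X_r$ is uniform on the sphere, $\mathbb E\,\psi(X_r)^2\le2(r+1)\gamma^{-r}$. Jensen's inequality then gives
$$\mathbb E\,\phi(X_r)\ge\tfrac r2\log\gamma-\tfrac12\log(2r+2)-\log C_0.$$
Finally $\psi(o_r)\ge1$, so
$$\log u(o_r)\ge\phi(o_r)\ge\tfrac r4\log\gamma-\tfrac12\log(2r+2)-\log C_0\longrightarrow\infty.$$

*Step 4. The limit.* Since $u\in\ell^2$, it attains its maximum at some vertex $z_r$. Outside $F_r$ we have $(\deg x+M)u(x)=\sum_{y\sim x}u(y)$, which forces $z_r\in F_r$.

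The functions $v_r=u/u(z_r)$ satisfy
$$0\le v_r\le1,\qquad v_r(z_r)=1,\qquad\|H_rv_r\|_\infty\to0.$$
By sparseness, $z_r\to\infty$, and $H_r$ agrees with $H$ on balls about $z_r$ whose radii tend to infinity. A subsequential limit of the $v_r$ is therefore a nonzero bounded solution of $H'v=0$ for some $H'\in\mathcal R(H)$.

Thus $0\in\Sigma_\infty(H)$, although $H\ge c/2$. ∎
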